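\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\CP{\mathbb{CP}}
\newcommand\Oscr{\mathscr{O}}
\newcommand\Rscr{\mathscr{R}}
\newcommand\cgot{\mathfrak{c}}
\newcommand\wt{\widetilde}
\newcommand\dibar{\overline\partial}
\newcommand\re{\operatorname{Re}}

\begin{document}

\title[Holomorphic Lagrangian submanifolds]{Holomorphic Lagrangian submanifolds of $\C^{2n}$\\
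and global Darboux coordinates on cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which Stein manifolds $X$ of dimension $n\ge 2$ are biholomorphic to locally closed
complex Lagrangian submanifolds of $\C^{2n}$. The only obstruction is topological: the symplectic
bundle $TX\oplus T^*X$ must be trivial. In particular, all Stein surfaces and threefolds occur.
When the obstruction vanishes, the whole cotangent bundle $T^*X$ is symplectically biholomorphic
to a Runge domain in $\C^{2n}$. Thus, Gromov's obstruction to exact Lagrangian embeddings of closed
real manifolds has no counterpart for Stein manifolds of dimension at least two. Both results come
from a Runge approximation theorem for exact holomorphic Lagrangian embeddings.
\end{abstract}

\maketitle

\section{Introduction}

The space $\C^{2n}$, with coordinates $(x,y)\in\C^n\times\C^n$, carries the holomorphic forms
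\begin{equation}\label{eq:forms}
	\lambda=y\cdot dx=\sum_{j=1}^n y_j\,dx_j,\qquad \omega=-d\lambda=\sum_{j=1}^n dx_j\wedge dy_j.
\end{equation}
A complex submanifold of dimension $n$ is {\em Lagrangian} if $\omega$ vanishes on it, and
{\em exact} if the restriction of $\lambda$ has a primitive. The familiar examples are graphs of
gradients, conormal bundles, and products of plane curves. Which Stein manifolds $X$ occur as
Lagrangian submanifolds of $\C^{2n}$? For $n=1$ the Lagrangian condition is void, and this is the
classical problem of embedding open Riemann surfaces in $\C^2$ (see S.\ Bell and R.\ Narasimhan
\cite{BN}). For $n\ge2$, every Stein $n$-manifold embeds in $\C^{2n}$ by Y.\ Eliashberg and
M.\ Gromov \cite{EG} and J.\ Sch\"urmann \cite{Sch}, so the difficulty is to reconcile injectivity
with the differential equation. There is one evident obstruction: a Lagrangian embedding
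trivialises the symplectic vector bundle $TX\oplus T^*X$.

In real symplectic geometry, the corresponding bundle condition suffices for a Lagrangian
immersion (M.\ Gromov \cite{G86}, J.\ Lees \cite{Lees}), but not for an embedding. Transverse
double points survive small perturbations, and Gromov proved in 1985 that no closed manifold has an
exact Lagrangian embedding in $\R^{2n}$ \cite{G85}. Hence the cotangent bundle of a closed manifold
is never exact symplectomorphic to a domain in $\R^{2n}$.

Earlier work in the holomorphic category concerns mainly contact targets, where double points
disappear in general position. A.\ Alarc\'on, F.\ Forstneri\v c and F.\ J.\ L\'opez \cite{AFLo}
embedded every open Riemann surface in $\C^3$ as a Legendrian curve and asked for methods that work
in higher dimensions. Forstneri\v c and F.\ L\'arusson proved the parametric h-principle for such
curves \cite{FL18} and constructed isotropic Stein submanifolds of high codimension in projectivised
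cotangent bundles \cite{FL22}. We know of no earlier general existence theorem for holomorphic
Lagrangian embeddings.

Our starting point is the proof by Alarc\'on, Forstneri\v c and L\'arusson of the Runge theorem for
Legendrian curves in $\CP^3$ \cite[Sect.\ 3]{AFLa}. In R.\ Bryant's formula \cite{Br}, such a curve
is given by two free functions $x,z$ and the quotient $y=dz/dx$, so there are no periods to kill.
They approximate the free functions, and they keep the curve regular and immersed by imposing
conditions of finite order at the critical points of $x$. We apply this idea to maps $x:X\to\C^n$,
whose critical locus is a hypersurface. It gives both an approximation theorem and a linear gluing
procedure, and the latter is accurate enough to keep double points from forming.

Our main result answers the above question for every $n\ge2$: {\em a Stein manifold $X$ of dimension
$n\ge 2$ is biholomorphic to a locally closed complex Lagrangian submanifold of $\C^{2n}$ if and only
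if $TX\oplus T^*X$ is topologically trivial as a symplectic bundle, and then $T^*X$ is exact
symplectically biholomorphic to a Runge domain in $\C^{2n}$} (see Theorem \ref{th:main} and
Corollary \ref{cor:main}). The condition always holds for $n=2,3$.

The paper is organised as follows.

Sect.\ \ref{sec:formulas} contains two formulas for Lagrangian maps. The first is the analogue of
Bryant's formula. The second, a version of A.\ Weinstein's construction \cite{We}, gives tubular
neighbourhoods and corrects approximate solutions.

In Sect.\ \ref{sec:approx} we prove a Runge theorem with the projection $x$ held fixed
(Theorem \ref{th:Runge}). It concerns a variant of the ramification modules of singularity theory,
studied by D.\ Mond \cite{Mo} and G.\ Ishikawa \cite{Is}. We deduce that compact pieces of an exact
Lagrangian immersion become polynomially convex after a small perturbation
(Proposition \ref{prop:convex}).

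Sect.\ \ref{sec:cap} contains the main new step, the extension of a Lagrangian embedding across a
convex cap (Theorem \ref{th:cap}). As in the embedding theorems of R.\ Andrist, Forstneri\v c,
T.\ Ritter and E.\ F.\ Wold \cite{AFRW} and Forstneri\v c \cite{F19}, we first straighten the map on
the attaching set by an automorphism. The idea of avoiding a set of codimension two by an
automorphism of the source is due to Forstneri\v c \cite{F03}. Here that set moves when the pieces
are glued, so we need estimates. These come from an elementary transversality lemma in the spirit
of S.\ Donaldson \cite{Do}.

In Sect.\ \ref{sec:HP} we treat handles and obtain the homotopy principle on compact sets, following
the inductive scheme of \cite{F03,F04}. In Sect.\ \ref{sec:cotangent} we pass to the whole cotangent
bundle by a symplectic version of the construction of Runge tubes by Forstneri\v c and Wold \cite{FW}.

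The submanifolds we construct are closed in a Runge domain. We do not prove that they can be made
closed in $\C^{2n}$ (see Problem \ref{prob:proper}), and the method says nothing about $n=1$.

\section{Representation formulas for Lagrangian maps}\label{sec:formulas}

Throughout, $X$ is a Stein manifold of pure dimension $n$, not necessarily connected, with a fixed
Riemannian metric. An {\em embedding} is an injective holomorphic immersion. Runge open sets are
Stein by definition. A holomorphic map $f=(x,y):X\to\C^{2n}$ is {\em exact Lagrangian} if
$y\cdot dx=dz$ for some $z\in\Oscr(X)$, called a {\em potential} of $f$. Symplectic automorphisms of
$\C^{2n}$ preserve this class of maps.

Suppose that $x:X\to\C^n$ has rank $n$ on a dense set. For a holomorphic function $h$, let $\nabla h$
be the meromorphic vector function with $dh=\nabla h\cdot dx$. The exact Lagrangian maps with first
component $x$ are then
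\begin{equation}\label{eq:Bryant}
	f=(x,\nabla z),
\end{equation}
where $z$ is subject only to the condition that $\nabla z$ has no poles.

Here is one way to meet this condition. Let $\theta$ be a holomorphic section of $\Lambda^nTX$ and put
$J=(dx_1\wedge\dots\wedge dx_n)(\theta)$. By Cramer's rule, every $1$-form $\beta$ satisfies
\begin{equation}\label{eq:Cramer}
	J\beta=\sum_{j=1}^n v_j\,dx_j,\qquad
	v_j=(dx_1\wedge\dots\wedge dx_{j-1}\wedge\beta\wedge dx_{j+1}\wedge\dots\wedge dx_n)(\theta).
\end{equation}
For $\chi\in\Oscr(X)$ and $\beta=2\chi\,dJ+J\,d\chi$, this gives a holomorphic $v$ with
$d(J^2\chi)=v\cdot dx$. We write $v=\nabla(J^2\chi)$ whatever the rank of $x$.

We turn to the second formula. Let $\alpha=dz-\lambda$ on $\C^{2n+1}$. Given any maps
$F=(f,z)=(x,y,z)$ into $\C^{2n+1}$ and $V=(V_x,V_y)$ into $\C^{2n}$, set
\[
	F_V=\bigl(f+V,\ z+y\cdot V_x+\tfrac12V_x\cdot V_y\bigr).
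\]
Expanding, we find that $F_V^*\alpha=F^*\alpha+\omega(V,df)+\frac12\omega(V,dV)$. Let
$\nu:T^*X\to\C^{2n}$ be a fibrewise linear injection with Lagrangian images, and take $V=\nu\beta$ for
a $1$-form $\beta$. In a local frame, $V=\sum\beta_i\nu_i$ with $\omega(\nu_i,\nu_j)=0$, so the
derivatives of $\beta$ drop out:
\begin{equation}\label{eq:correction}
	F_{\nu\beta}^*\alpha=F^*\alpha+\omega(\nu\beta,df)+Q_\nu(\beta),\qquad
	Q_\nu(\beta)=\tfrac12\sum_{i,j}\beta_i\beta_j\,\omega(\nu_i,d\nu_j).
\end{equation}

A {\em formal Lagrangian immersion} is a continuous, fibrewise complex linear injection
$\phi:TX\to\C^{2n}$ with $\phi^*\omega=0$. We call $\nu$ a {\em complement} of $\phi$ if
$\omega(\nu\beta,\phi\,\cdot)=\beta$ for all $\beta$. To find one, choose any bundle map $\nu_0$
satisfying this affine condition, define $b:T^*X\to TX$ by
$\beta(b\beta')=-\frac12\omega(\nu_0\beta,\nu_0\beta')$, and put $\nu=\nu_0+\phi\circ b$. If $\phi$ is
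holomorphic, Cartan's Theorem B lets us take $\nu_0$, and hence $\nu$, holomorphic.

We identify $X$ with the zero section of $T^*X$ and denote the tautological $1$-form by $\lambda_X$.
A map $\Theta$ from an open subset of $T^*X$ to $\C^{2n}$ is {\em exact symplectic} if
$\Theta^*\lambda-\lambda_X$ is exact.

\begin{lemma}\label{lem:Weinstein}
Let $f$ be an exact Lagrangian embedding of a Stein open set $U\subset X$, and let $K\subset U$ be
compact. Then $f$ extends to an exact symplectic embedding $\Theta$ of a neighbourhood of $K$ in
$T^*X$. If $f(K)$ is polynomially convex, we can arrange that $\Theta(W)$ is Runge in $\C^{2n}$
for every open subset $W$ of this neighbourhood which is Runge in $T^*X$.
\end{lemma}

\begin{proof}
Let $\nu$ be a holomorphic complement of $df$ and put $\Theta_0(p,\beta)=f(p)+\nu\beta$. The
computation \eqref{eq:correction}, carried out on $T^*U$, shows that $\Theta_0^*\lambda-G^*\lambda_X$
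is exact, where $G(p,\beta)=(p,-\beta-Q_\nu(\beta))$. The map $G$ is invertible near the zero section,
and $\Theta=\Theta_0\circ G^{-1}$ is exact symplectic. It is locally biholomorphic and injective on
$K$, hence injective near $K$.

If $f(K)$ is polynomially convex, shrink the neighbourhood so that its image $O$ is Runge.
Holomorphic functions on $\Theta(W)$ are limits of functions $h\circ\Theta^{-1}\in\Oscr(O)$ with
$h\in\Oscr(T^*X)$, and these are limits of polynomials.
\end{proof}

\section{Approximation with a fixed projection and polynomial convexity}\label{sec:approx}

Let $x:X\to\C^n$ be a holomorphic map with discrete fibres. Denote by $\Rscr\subset\Oscr_X$ the sheaf
of germs $h$ for which $\nabla h$ and $\nabla\nabla h$ are holomorphic. It is a sheaf of local algebras
which contains all holomorphic functions of $x$ and agrees with $\Oscr_X$ off the critical locus of $x$.
If $(x,y)$ is an exact Lagrangian immersion and $h\in\Rscr(X)$, then
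\begin{equation}\label{eq:shear}
	(x,\ y+\nabla h)
\end{equation}
is again an exact Lagrangian immersion, because $d(\nabla h)$ vanishes on $\ker dx$. The following
result takes the place of Royden's theorem in \cite{AFLa}.

\begin{theorem}\label{th:Runge}
Let $K\subset X$ be compact and $\Oscr(X)$-convex. For every section $h$ of $\Rscr$ near $K$ there are
$h_k\in\Rscr(X)$ such that $h_k\to h$ and $\nabla h_k\to\nabla h$ uniformly on a neighbourhood of $K$.
\end{theorem}

\begin{proof}
We first check that $X'=(X,\Rscr)$ is a reduced complex space. Locally, $x$ is a finite map $U\to V$
onto an open subset of $\C^n$. Let $\Omega_x=\Omega^1_U/(dx_1,\dots,dx_n)$. The germs $h$ with
holomorphic $\nabla h$ form the kernel $\Rscr_1$ of the map $\Oscr_U\to\Omega_x$, $h\mapsto[dh]$, and
$\Rscr$ is the kernel of $\Rscr_1\to\Omega_x^{\oplus n}$, $h\mapsto[d\nabla h]$. By the Leibniz rule,
both maps are $\Oscr_V$-linear. Hence $x_*\Rscr$ is a coherent $\Oscr_V$-algebra. Its stalk at $v$ is
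the product of the local rings $\Rscr_p$ with $x(p)=v$. Therefore the finite map from $U$ to the
analytic spectrum of $x_*\Rscr$ (see \cite[Chap.\ 1]{Fi}) is bijective, and it identifies this spectrum
with $(U,\Rscr)$.

The identity map $X\to X'$ is finite and generically biholomorphic, so it is the normalisation. A
reduced space with Stein normalisation is Stein (R.\ Narasimhan \cite{Na}). Thus $X'$ is Stein.

Next we claim that if $Y\to Y'$ is a holomorphic homeomorphism of finite dimensional reduced Stein
spaces, then each compact $\Oscr(Y)$-convex set $L$ is $\Oscr(Y')$-convex. We use induction on the
dimension, the case of dimension zero being clear. The conductor $\cgot$, that is, the annihilator of
$\Oscr_Y/\Oscr_{Y'}$, is a coherent ideal in both structure sheaves. Its zero set $S$ is nowhere dense,
since a holomorphic homeomorphism of manifolds is biholomorphic. Let $p\notin L$.

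If $p\notin S$, take a section of $\cgot$ which equals $1$ at $p$, and multiply it by a high power of a
function in $\Oscr(Y)$ which equals $1$ at $p$ and has modulus less than $1$ on $L$. The product lies in
$\Oscr(Y')$ and separates $p$ from $L$.

If $p\in S$, the inductive hypothesis and Cartan's extension theorem give $g\in\Oscr(Y')$ with $g(p)=1$
and $|g|<1/2$ on $L\cap S$. Choose a Runge neighbourhood $U$ of $L$ in $Y$ with $|g|<1/2$ on $U\cap S$.
The classes of $g^k$ tend to zero in the Fr\'echet space $\Gamma(U,\Oscr_Y/\cgot)$. By Theorem B and the
open mapping theorem, there are $c_k\in\Gamma(U,\cgot)$ with $g^k-c_k\to0$ uniformly on $L$. By Runge
approximation for coherent sheaves, we may take $c_k\in\Gamma(Y,\cgot)$. Then $g^k-c_k\in\Oscr(Y')$
equals $1$ at $p$, which proves the claim.

The Oka--Weil theorem on $X'$, applied to a compact $\Oscr(X)$-convex neighbourhood of $K$, now gives
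$h_k\to h$. By \eqref{eq:Cramer}, $J\nabla h_k\to J\nabla h$ for a local Jacobian $J$ of $x$. The maximum
principle on small discs whose boundaries avoid $\{J=0\}$ yields $\nabla h_k\to\nabla h$.
\end{proof}

A generic map from a real hypersurface in $X$ to $\C^n$ has no zeros. We shall use the following
quantitative form of this fact twice.

\begin{lemma}\label{lem:avoid}
Let $S$ be a compact subset of a smooth real hypersurface in $X$, and let $w$ be a positive Lipschitz
function on a neighbourhood $U$ of $S$. Let $\sigma_N,v_{N,1},\dots,v_{N,m}:U\to\C^n$ be holomorphic maps.
Assume that, for some $k\ge1$ and all large integers $N$,
\begin{enumerate}[\rm (i)]
\item $|d\sigma_N|$ and $|dv_{N,i}|$ are at most $N^kw^N$ on $U$, and
\item for each $p\in S$, the set $\{\sum_i a_iv_{N,i}(p):|a_i|\le1\}$ contains the ball of radius
$N^{-k}w(p)^N$ about $0$.
\end{enumerate}
Put $l=2n(2k+1)+1$. For every large $N$ there are $a_i\in\C$ with $|a_i|\le1$ such that
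$|\sigma_N+\sum_i a_iv_{N,i}|\ge N^{-l}w^N$ on the $N^{-l}$-neighbourhood of $S$.
\end{lemma}

\begin{proof}
Write $\sigma_a=\sigma_N+\sum a_iv_{N,i}$ and $\delta=N^{-l}$. Choose a $\delta$-net in $S$ with
$O(\delta^{1-2n})$ points. At a net point $p$, condition (ii) shows that the $n$ singular values of the
map $a\mapsto\sum a_iv_{N,i}(p)$ are at least $m^{-1/2}N^{-k}w(p)^N$. Hence the points $a$ of the unit
polydisc with $|\sigma_a(p)|\le N^{k+1}\delta\,w(p)^N$ form a set of volume $O((N^{2k+1}\delta)^{2n})$.
The union of these sets over the net has volume $O(1/N)$, so we can choose $a$ outside it.

On the ball of radius $2\delta$ about a net point $p$, the ratio $w^N/w(p)^N$ is bounded independently
of $N$. By (i), on this ball we have
$|\sigma_a|\ge(N^{k+1}-O(N^k))\,\delta\,w(p)^N\ge\delta w^N$ for large $N$.
\end{proof}

In both applications, condition (ii) will follow from the identity
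\begin{equation}\label{eq:span}
	\nabla(x_jh^N)-x_j\nabla(h^N)=h^Ne_j,\qquad j=1,\dots,n,
\end{equation}
where $e_1,\dots,e_n$ is the standard basis of $\C^n$. We put $x_0=1$. A {\em double pair} of a map is
a pair of distinct points with the same image.

\begin{proposition}\label{prop:convex}
Let $L\subset X$ be compact. Every exact Lagrangian immersion $X\to\C^{2n}$ can be approximated
uniformly on a neighbourhood of $L$ by exact Lagrangian immersions $f:X\to\C^{2n}$ such that $f$ has
finitely many double pairs in $L$, and $f(K)$ is polynomially convex for every compact
$\Oscr(X)$-convex set $K\subset L$.
\end{proposition}

\begin{proof}
Enlarge $L$ so that it is $\Oscr(X)$-convex, and choose a smoothly bounded open set $D\Subset X$
containing it. We modify the given map $f=(x,y)$ three times.

First we make the fibres of $x$ discrete. For a polynomial $P$ of degree at most $2n+1$ on $\C^n$, put
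$x_P=x+(\operatorname{grad}P)(y)$. Then $(x_P,y)$ is the composition of $f$ with a symplectic
automorphism. Consider the manifold of tuples $(p_0,\dots,p_n)\in X^{n+1}$ with pairwise distinct values
$y(p_i)$. Since the gradient of $P$ can be prescribed at $n+1$ points, the map
\[
	(p_0,\dots,p_n,P)\longmapsto\bigl(x_P(p_i)-x_P(p_0)\bigr)_{i=1}^n\in\C^{n^2}
\]
is a submersion. By Sard's theorem, for almost every $P$ the tuples lying in one fibre of $x_P$ form a
set of dimension at most $n$. If a fibre contained a disc, then $y$ would be nonconstant on it, and we
would obtain an $(n+1)$-dimensional family of such tuples. We take a small generic $P$ and rename $x_P$
as $x$.

Second, we move $f(bD)$ far away; compare E.\ Bishop's almost proper maps \cite{Bi}. Fix $R>\max_L|f|$.
Theorem \ref{th:Runge}, applied to the sets $L\cup\{p\}$ with $p\in bD$, gives finitely many
$h_i\in\Rscr(X)$ with $|h_i|<1/2$ near $L$ and $w:=\max_i|h_i|>2$ near $bD$. Apply Lemma \ref{lem:avoid}
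to $S=bD$, $\sigma_N=y$ and the maps $\nabla(x_jh_i^N)$, $0\le j\le n$. We obtain functions
$h=\sum a_{ij}x_jh_i^N\in\Rscr(X)$ with $|y+\nabla h|\ge N^{-l}2^N$ on $bD$, while $\nabla h\to0$ near $L$
as $N\to\infty$. In view of \eqref{eq:shear}, we may thus assume that $\max_L|f|<R<\min_{bD}|f|$.

Third, we put the double pairs in general position. They lie in the analytic subset
$\Gamma=\{(p,p'):p\ne p',\ x(p)=x(p')\}$ of the complement of the diagonal, and $\dim\Gamma\le n$. Since
$f$ is an immersion, the double pairs in $\overline D$ of all small deformations \eqref{eq:shear} lie in
one compact set $\Gamma_0\subset\Gamma$. For $(p,p')\in\Gamma_0$, apply Theorem \ref{th:Runge} to the
sections equal to $x_j$ near $p$ and to $0$ near $p'$. By compactness, we get a finite dimensional space
$H\subset\Rscr(X)$ such that $h\mapsto\nabla h(p)-\nabla h(p')$ maps $H$ onto $\C^n$ for all $(p,p')$ near
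$\Gamma_0$. By Sard's theorem on each stratum of $\Gamma$, for almost every $h\in H$ the double pairs of
\eqref{eq:shear} near $\Gamma_0$ form a countable analytic set, hence a discrete one. Taking $h$ small, we
may assume that only a finite set $F\subset\overline D$ takes part in double pairs in $\overline D$.

It remains to verify polynomial convexity; compare \cite[Lemma 2.1]{F19}. Let $\mathbb B$ be the open
ball of radius $R$. The map $f:D\cap f^{-1}(\mathbb B)\to\mathbb B$ is proper, so its image $Y$ is a
closed subvariety of $\mathbb B$. The polynomial hull of $f(K)$ is therefore its $\Oscr(Y)$-hull. Any
function in $\Oscr(X)$ vanishing to a sufficiently high order on $F$ descends to a holomorphic function
on $Y$, because $f_*\Oscr/\Oscr_Y$ is coherent and supported in $f(F)$. Such functions separate $K$ from
every point outside $K\cup F$. So the hull is the union of $f(K)$ and a finite set, and the Oka--Weil
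theorem shows that it equals $f(K)$.
\end{proof}

\section{Lagrangian embeddings extend across convex caps}\label{sec:cap}

We need two results of Forstneri\v c. The first is the symplectic Anders\'en--Lempert theorem
\cite[Proposition 2.3 and Remark]{F95}; see also \cite[Sect.\ 2]{FK}.

\begin{theorem}[Forstneri\v c \cite{F95}]\label{th:AL}
Let $W$ be a Stein manifold and $E_t:W\to\C^{2n}$, $t\in[0,1]$, a smooth isotopy of biholomorphic maps
onto Runge open sets, with $E_t^*\lambda-E_0^*\lambda$ exact for all $t$. Then there are symplectic
automorphisms $\Phi_k$ of $\C^{2n}$ such that $\Phi_k\circ E_0\to E_1$ locally uniformly.
\end{theorem}

The theorem is often stated with $H^1(W,\C)=0$. That assumption serves only to make the generating
vector fields Hamiltonian, which here follows from exactness. The proof approximates the Hamiltonians
by sums of powers of linear forms, whose flows are shears.

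The second result is the splitting lemma \cite[Theorem 4.1]{F03}, \cite[Theorem 9.7.1]{F17}.

\begin{theorem}[Forstneri\v c \cite{F03}]\label{th:split}
Let $A,B\subset X$ be compact sets such that $A\cup B$ and $C=A\cap B$ have bases of Stein
neighbourhoods and $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. Given an open set
$\wt C\supset C$, there are open neighbourhoods $A',B',C'$ of $A,B,C$ with the following property. For
every $\eta>0$ there is $\epsilon>0$ such that each embedding $\gamma:\wt C\to X$ which is
$\epsilon$-close to the identity satisfies $\gamma\circ a=b$ on $C'$, for some embeddings $a:A'\to X$ and
$b:B'\to X$ which are $\eta$-close to the identity.
\end{theorem}

\begin{definition}\label{def:cap}
Let $D\subset X$ be a compact set with a basis of Stein neighbourhoods. A {\em cap chart} for $D$ is a
Runge open set $V\Subset X$, with holomorphic coordinates $u=(u_1,\dots,u_n)$ near $\overline V$, such that
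\begin{enumerate}[\rm (a)]
\item $V$ and $D\cap\overline V$ are convex in these coordinates,
\item $D\cap bV$ is nonempty and $\re u_1<0$ on it, and
\item some holomorphic section $\theta$ of $\Lambda^nTX$ has no zeros on $\overline V$.
\end{enumerate}
For $t\ge0$ we write $D_t^-=D\setminus(V\cap\{\re u_1>t\})$ and $D_t^+=D\cap V\cap\{\re u_1\ge t\}$.
\end{definition}

\begin{theorem}\label{th:cap}
Let $n\ge2$, let $V$ be a cap chart for $D$, and let $f$ be an exact Lagrangian embedding of a Stein
neighbourhood of $D_3^-$. Then $f$ can be approximated uniformly on a neighbourhood of $D_2^-$ by exact
Lagrangian embeddings of neighbourhoods of $D$.
\end{theorem}

The plan is to write $f$ over a slab as the graph of a gradient, and to replace the potential by an
entire function. The new graph will in general meet the rest of the image of $f$. We therefore use
only the part of it which lies over a sheared copy of the cap. On one side of a real hyperplane the
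shear is almost the identity, and on the other side it carries the cap far away. Intersections can then
occur only in a thin layer around the hyperplane, where Lemma \ref{lem:avoid} excludes them.

\begin{proof}
We may assume that $D\ne D_3^-$. Put $A=D_2^-$, $B=D_1^+$ and $C=A\cap B$, and identify $V$ with its image
in $\C^n$.

\smallskip\noindent
{\em Step 1: Choice of sets.}
Let $U$ be a relatively compact open neighbourhood of $D_3^-$ in the domain of $f$. Choose compact convex
sets $Q_0,Q_1,Q_2\subset U\cap V$, with $Q_0$ a polytope, such that
\[
	D_0^+\cap D_3^-\subset Q_0^\circ,\qquad Q_0\subset Q_1^\circ,\qquad Q_1\subset Q_2^\circ.
\]
They are $\Oscr(X)$-convex since $V$ is Runge. By Proposition \ref{prop:convex}, we may assume that
$f(Q_2)$ is polynomially convex and that $f$ is still an embedding of $U$. Choose also
\begin{itemize}
\item a compact neighbourhood $Z\subset U$ of $D_1^-$ with $\re u_1<5/4$ on $Z\cap Q_1$,
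\item a compact neighbourhood $B_1\subset V$ of $B$ with $B_1\cap\{\re u_1\le3\}\subset Q_0^\circ$,
\item an open neighbourhood $\wt C\Subset Q_0^\circ\cap\{\re u_1<9/4\}$ of $C$.
\end{itemize}
Let $A',B',C'$ be given by Theorem \ref{th:split}, shrunk so that $A'\Subset U$ and $B'\Subset V$. For a
small Stein neighbourhood $\Omega$ of $D$ and a small $\tau>0$, the sets
\[
	\Omega_A=\Omega\setminus(V\cap\{\re u_1\ge2+\tau\}),\qquad
	\Omega_B=\Omega\cap V\cap\{\re u_1>1-\tau\}
\]
and $\Omega_C=\Omega_A\cap\Omega_B$ are open and relatively compact in $A'$, $B'$ and $C'$, respectively.

Write $\Oscr^2$ for spaces of square integrable holomorphic functions. A cut-off function of $\re u_1$ and
H\"ormander's solution of the $\dibar$-equation on $\Omega$ show that every element of
$\Oscr^2(\Omega_C)$ is a difference of elements of $\Oscr^2(\Omega_A)$ and $\Oscr^2(\Omega_B)$. The
function $\theta_0=(du_1\wedge\dots\wedge du_n)(\theta)$ has no zeros on $\overline V$. Hence the operator
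\begin{equation}\label{eq:Cousin}
	\Oscr^2(\Omega_A)\oplus\Oscr^2(\Omega_B)\longrightarrow\Oscr^2(\Omega_C),\qquad
	(\chi_A,\chi_B)\longmapsto J^2\chi_A-\chi_B,
\end{equation}
is surjective for $J=\theta_0$. It follows that it has uniformly bounded right inverses for all
$J\in\Oscr(\Omega_C)$ which are uniformly close to $\theta_0$.

We now fix $\eta>0$, as small as the data chosen so far and the desired approximation require, and let
$\epsilon\in(0,\eta)$ be given by Theorem \ref{th:split}.

\smallskip\noindent
{\em Step 2: Straightening.}
Identify $T^*V$ with $V\times\C^n\subset\C^{2n}$. By Lemma \ref{lem:Weinstein}, $f$ extends to a symplectic
embedding $\Theta$ of a convex open neighbourhood $W$ of $Q_1\times\{0\}$ which maps convex open subsets of
$W$ to Runge sets. For a point $\xi_0\in W$, the maps
\[
	\xi\longmapsto\Theta(\xi_0)+t^{-1}\bigl(\Theta(\xi_0+t(\xi-\xi_0))-\Theta(\xi_0)\bigr)
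\]
connect an affine symplectic map to $\Theta$ as in Theorem \ref{th:AL}. So $\Theta$ is a limit of symplectic
automorphisms, and their inverses converge to $\Theta^{-1}$ on $\Theta(W)$. We fix one of these inverses,
$\Psi$, such that
\[
	\hat f:=\Psi\circ f=(g,y)
\]
has first component $g$ within $\epsilon/2$ of the identity on $Q_1$. Let $z$ be a potential of $\hat f$.

As $\eta$ is small, $g$ has an inverse branch $s$ near $Q_0$, with values in $Q_1$ and close to the
identity. Moreover, $g(\wt C)\subset Q_0\cap\{\re x_1\le19/8\}$ and $s\circ g$ is the identity on $\wt C$.
With $h=z\circ s$, we have $\hat f(s(x))=(x,\nabla h(x))$ near $Q_0$. Choose a regular value $c\in(5/2,3)$
of $\re g_1:U\to\R$, and put $Q=Q_0\cap\{\re x_1\le c\}$. Since $\hat f$ is injective, the choice of $Z$ gives
\begin{equation}\label{eq:disjoint}
	\hat f(Z)\cap\{(x,\nabla h(x)):x\in Q,\ \re x_1\ge3/2\}=\varnothing.
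\end{equation}
From now on $N$ is a large integer, and implied constants do not depend on $N$.

\smallskip\noindent
{\em Step 3: An entire potential.}
We claim that there are constants $\kappa,l>0$ and functions $h_N\in\Oscr(\C^n)$ such that
\begin{enumerate}[\rm (A)]
\item $h_N-h=O(e^{-\kappa N})$ on $g(\wt C)$,
\item $\nabla h_N\to\nabla h$ uniformly on $Q$, and
\item $|y(p)-\nabla h_N(g(p))|\ge N^{-l}$ for all $p\in Z$ with $|\re g_1(p)-c|\le N^{-l-1}$.
\end{enumerate}
Write $Q=\{|q_1|\le1,\dots,|q_m|\le1\}$, where $q_1=e^{x_1-c}$ and the remaining $q_i$ consist of
exponentials of affine functions and small nonzero multiples of $x_1,\dots,x_n$. Then
$q=(q_1,\dots,q_m):\C^n\to\C^m$ is a proper embedding. By Cartan's extension theorem, $h=H\circ q$ near $Q$
for a function $H$ holomorphic near the closed unit polydisc. Let $H_N$ be the part of its Taylor series of
degree at most $N$ in each variable. Then $H_N\to H$ exponentially fast near the closed polydisc. We set
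\begin{equation}\label{eq:hN}
	h_N=H_N\circ q+N^{-2}\sum_{I}\sum_{j=0}^n a_{I,j}\,x_j\,q_I^N,\qquad q_I=\prod_{i\in I}q_i,
\end{equation}
where $I$ runs through the subsets of $\{1,\dots,m\}$ containing $1$, and $|a_{I,j}|\le1$. Conditions (A)
and (B) hold for any such coefficients, since $|q_I|\le1$ on $Q$ and $|q_I|\le e^{-1/8}$ on $g(\wt C)$.

To arrange (C), let $S$ be the part of the hypersurface $\{\re g_1=c\}$ in a compact neighbourhood of $Z$
in $U$. Apply Lemma \ref{lem:avoid} with
\[
	w=\prod_{i=1}^m\max(1,|q_i\circ g|),\qquad \sigma_N=y-\nabla(H_N\circ q)\circ g,
\]
and the maps $-N^{-2}\nabla(x_jq_I^N)\circ g$. All their derivatives are $O(N^2w^N)$, because the Taylor
coefficients of $H$ are absolutely summable. At a point $p\in S$ we have $|q_1(g(p))|=1$, so
$w(p)=|q_I(g(p))|$ for the set $I=\{i:|q_i(g(p))|\ge1\}$, which contains $1$. By \eqref{eq:span}, the
hypotheses of the lemma hold with $k=3$. Since $c$ is a regular value, the points in (C) lie within
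$O(N^{-l-1})$ of $S$. As $w\ge1$, the lemma gives (C).

\smallskip\noindent
{\em Step 4: Gluing.}
Put $M=N^{2l+2}$ and consider the automorphism
\begin{equation}\label{eq:psi}
	\psi(u)=\bigl(u_1,\ u_2+e^{M(u_1-c)},\ u_3,\dots,u_n\bigr)
\end{equation}
of $\C^n$. This is where we use that $n\ge2$. For large $N$, the embedding $\psi^{-1}\circ g$ is
$\epsilon$-close to the identity on $\wt C$. Theorem \ref{th:split} gives embeddings $a,b$, depending on
$N$ and $\eta$-close to the identity, with $g\circ a=\psi\circ b$ on $C'$. Define $\tilde x:\Omega\to\C^n$ by
\[
	\tilde x=g\circ a\ \text{ on }\Omega_A,\qquad \tilde x=\psi\circ b\ \text{ on }\Omega_B.
\]
Since $\eta$ is small, the sets $a(A')$ lie in a fixed compact subset of $U$, we have $a(D_1^-)\subset Z$
and $b(B)\subset B_1$, the differential $db$ is close to the identity on $B$, and $\re b_1\ge3/2$ on $D_2^+$.

On $C'$, the map $g\circ a$ is $2\eta$-close to the identity. So
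$J=(d\tilde x_1\wedge\dots\wedge d\tilde x_n)(\theta)$ is close to $\theta_0$ on $\Omega_C$. By
\eqref{eq:Cousin} and (A), we can solve
\[
	J^2\chi_A-\chi_B=(h_N-h)\circ\tilde x\quad\text{on }\Omega_C,
\]
where $\chi_A$, $\chi_B$ and their derivatives are $O(e^{-\kappa N})$ on compact subsets of $\Omega_A$ and
$\Omega_B$. As $z\circ a=h\circ\tilde x$ on $\Omega_C$, the functions $z\circ a+J^2\chi_A$ and
$h_N\circ\tilde x+\chi_B$ agree there and define $\tilde z\in\Oscr(\Omega)$. Write $\wt\nabla$ for the
gradient with respect to $\tilde x$, which is locally biholomorphic on $\Omega_B$. By \eqref{eq:Cramer}, the map
\[
	\tilde y=\begin{cases} y\circ a+\wt\nabla(J^2\chi_A)&\text{on }\Omega_A,\\
	(\nabla h_N)\circ\tilde x+\wt\nabla\chi_B&\text{on }\Omega_B\end{cases}
\]
is well defined and holomorphic, and $d\tilde z=\tilde y\cdot d\tilde x$. Thus $\tilde f=(\tilde x,\tilde y)$
is exact Lagrangian. The maps $g\circ a$ are bounded on $A'$ uniformly in $N$, so
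\begin{equation}\label{eq:close}
	\tilde f-\hat f\circ a=O(e^{-\kappa N})\quad\text{on compact subsets of }\Omega_A.
\end{equation}

\smallskip\noindent
{\em Step 5: Injectivity.}
The maps $a$ form a normal family whose limits are embeddings near $A$. By \eqref{eq:close}, $\tilde f$ is an
embedding near $A$ for large $N$. It is an embedding near $B$ because $\tilde x$ is. It remains to exclude
double pairs with one point in $A\setminus B\subset D_1^-$ and the other in $B\setminus A\subset D_2^+$.

Suppose that for arbitrarily large $N$ we have $\tilde f(p_1)=\tilde f(p_2)$ with $p_1\in D_1^-$ and
$p_2\in D_2^+$. Put $p=a(p_1)\in Z$, $u=b(p_2)\in B_1$, and $x=g(p)=\psi(u)$. Since $g(Z)$ and $B_1$ are
bounded, \eqref{eq:psi} gives
\begin{equation}\label{eq:bounded}
	e^{M(u_1-c)}=O(1).
\end{equation}
Hence $(d\psi_u)^{-1}=O(M)$, and so $\wt\nabla\chi_B(p_2)=O(Me^{-\kappa N})$. Comparing the values of
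$\tilde y$ at $p_1$ and $p_2$, we get
\begin{equation}\label{eq:small}
	y(p)-\nabla h_N(g(p))=O(Me^{-\kappa N}).
\end{equation}

Assume first that $\re u_1\le c-M^{-1/2}$. Then $|x-u|\le e^{-\sqrt M}$, and $u$ lies in the compact subset
$B_1\cap\{\re u_1\le3\}$ of $Q_0^\circ$. Thus $x\in Q$ and $\re x_1=\re u_1\ge3/2$. By (B) and
\eqref{eq:small}, the point $\hat f(p)$ is arbitrarily close to $(x,\nabla h(x))$ for large $N$. This is
impossible, since the two sets in \eqref{eq:disjoint} are compact and disjoint.

Otherwise, \eqref{eq:bounded} shows that $|\re g_1(p)-c|=|\re u_1-c|\le M^{-1/2}=N^{-l-1}$. Then
\eqref{eq:small} contradicts (C), because $M$ is a fixed power of $N$.

Hence $\Psi^{-1}\circ\tilde f$ is an exact Lagrangian embedding near $D$ for large $N$. By
\eqref{eq:close}, it is as close as we wish to $f\circ a$ on a fixed neighbourhood of $A$, and $f\circ a$ is
close to $f$ by the choice of $\eta$.
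\end{proof}

\section{The homotopy principle on compact sets}\label{sec:HP}

Let $n\ge2$ and fix a formal Lagrangian immersion $\phi$ of $X$. We call a map {\em admissible} near a
compact set $S\subset X$ if it is an exact Lagrangian embedding of a neighbourhood of $S$ whose differential
is homotopic to $\phi$ over $S$ through formal Lagrangian immersions. Such a homotopy extends over a
neighbourhood of $S$.

\begin{theorem}\label{th:compact}
Let $K\subset L$ be compact subsets of $X$, with $K$ being $\Oscr(X)$-convex. Every map which is admissible
near $K$ can be approximated uniformly on $K$ by maps which are admissible near $L$.
\end{theorem}

We begin with the smooth problem on a handle. Let $\Sigma$ be an open subset of $\R^n$ in a holomorphic chart
of $X$, so that $TX|_\Sigma=T\Sigma\otimes\C$. Differentials of maps from $\Sigma$ are extended complex linearly.

\begin{lemma}\label{lem:handle}
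Let $K\subset X$ and $E\subset\Sigma$ be compact. Let $f$ be an exact Lagrangian immersion near $K$ with
potential $z$, and assume that $\phi=df$ near $K$. Then there is a smooth map $F_0=(f_0,z_0)$ from a
neighbourhood of $E$ in $\Sigma$ to $\C^{2n+1}$, equal to $(f,z)$ near $K$, such that $F_0^*\alpha=0$ and
$df_0$ is a formal Lagrangian immersion homotopic to $\phi$ relative to a neighbourhood of $K$.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is smooth, and we fix a smooth complement $\nu$ of it. Triangulate a compact
neighbourhood of $E$ in $\Sigma$ so finely that the following hold. First, $f$ is defined and $\phi=df$ near
the union $P_0$ of the simplices meeting $K$. Second, near each $n$-simplex the $x$-component of $\phi$ is
invertible in suitable linear symplectic coordinates on $\C^{2n}$.

Extend the $2$-jet of $(f,z)$ from a neighbourhood of $P_0$ to a section of $J^2(\Sigma,\C^{2n+1})$ satisfying
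\[
	(x_{,j},y_{,j})=\phi(\partial/\partial u_j),\qquad z_{,j}=y\cdot x_{,j},\qquad
	z_{,ij}=y_{,i}\cdot x_{,j}+y\cdot x_{,ij},
\]
where indices after commas denote formal derivatives. The last expression is symmetric in $i,j$ because
$\phi^*\omega=0$. For a map with one of these $2$-jets at a point, the pullback of $\alpha$ has vanishing
$1$-jet there.

We apply the relative holonomic approximation theorem \cite[Theorem 3.1.1]{EM}. After a $C^0$-small isotopy
of the triangulation, fixed near $P_0$, it gives a smooth map $F$ near the union of $P_0$ and the
$(n-1)$-skeleton, equal to $(f,z)$ near $P_0$, whose $2$-jet is as close to this section as we wish. Then
$F^*\alpha$ is $C^1$-small. By \eqref{eq:correction} and the pointwise implicit function theorem, the
equation $F_{\nu\beta}^*\alpha=0$ has a unique small solution $\beta$. It is $C^1$-small and vanishes near
$P_0$. Put $F_0=F_{\nu\beta}$, and deform $\phi$ slightly so that $\phi=df_0$ near the skeleton.

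On each remaining $n$-simplex, use the chosen symplectic coordinates, adding a quadratic form to $z$ so that
$\alpha$ is preserved. The condition $\det(\partial x_i/\partial u_j)\ne0$ on maps $x:\Sigma\to\C^n$ is open
and ample, since the complement of a complex hyperplane is connected and has full convex hull. By Gromov's
convex integration theorem \cite[Theorem 18.4.1]{EM}, $x$ extends from a neighbourhood of the boundary to the
simplex with invertible differential, homotopic to the $x$-component of $\phi$ relative to the boundary.
Extend $z$ arbitrarily, and define $y$ by $dz=y\cdot dx$. The linear Lagrangian injections with a given
invertible $x$-component form an affine space, so the homotopy lifts to one from $df_0$ to $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:compact}]
Choose a smooth strongly plurisubharmonic Morse exhaustion function $\rho$ on $X$, with distinct critical
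values and with $0$ a regular value, such that $K\subset\{\rho<0\}$ and the given map is admissible near
$\{\rho\le0\}$. We may assume that $\rho$ has the quadratic normal form of \cite[Sect.\ 6]{F03} at each
critical point. It suffices to carry out finitely many extensions of the following two kinds, each with
approximation on $K$.

\smallskip\noindent
{\em The noncritical case.} We pass from $\{\rho\le c_1\}$ to $\{\rho\le c_2\}$, assuming that
$K\subset\{\rho<c_1\}$ and that $[c_1,c_2]$ contains no critical value.

Fix $c\in[c_1,c_2]$. At each point $p$ with $\rho(p)=c$ there are holomorphic coordinates centred at $p$ in
which $\rho$ is strongly convex and $d\rho_p=d\re u_1$. Let $V$ be a coordinate ball about $p$, so small that
it is Runge, misses $K$, and satisfies Definition \ref{def:cap}(c). By strong convexity, $\re u_1<0$ on
$bV\cap\{\rho\le c\}$. After an affine change of $u_1$, this still holds and $\re u_1(p)>3$. Choose finitely
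many such charts $V_j$, and smooth functions $\chi_j\ge0$ with compact support in $V_j\cap\{\re u_1>3\}$, whose
sum is at most $1$ and equals $1$ near $\{\rho=c\}$.

For $c'<c''$ close enough to $c$, the sets
\[
	D_j=\bigl\{\rho\le c'+(c''-c')(\chi_1+\dots+\chi_j)\bigr\}
\]
are strongly pseudoconvex and increase from $\{\rho\le c'\}$ to $\{\rho\le c''\}$. Moreover, $V_j$ is a cap
chart for $D_j$, and $K\subset(D_j)_2^-\subset(D_j)_3^-\subset D_{j-1}$. Theorem \ref{th:cap} takes us from
$D_{j-1}$ to $D_j$. The new map is admissible because, by convexity, $D_j$ deformation retracts onto
$(D_j)_2^-$. Compactness of $[c_1,c_2]$ completes this case.

\smallskip\noindent
{\em The critical case.} At a local minimum of $\rho$ a new component appears. On a small ball around the
minimum we take an affine Lagrangian embedding, and the other components fall under the previous case.

Consider a critical point of positive index, and normalise its value to be $0$. We use
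\cite[Lemma 6.7]{F03} (see also \cite[Sect.\ 3.11]{F17}). For small $c_0>0$, it provides $t_0\in(0,c_0)$, a
closed disc $E$ contained in $\R^n$ in a holomorphic chart, and a strongly plurisubharmonic function $\tau$ on
$\{\rho<3c_0\}$ without critical values in $(0,2c_0]$, such that
\begin{gather*}
	\{\rho\le-c_0\}\cup E\subset\{\tau\le0\}\subset\{\rho\le-t_0\}\cup E,\\
	\{\rho\le c_0\}\subset\{\tau\le2c_0\}\Subset\{\rho<3c_0\}.
\end{gather*}
We take $c_0$ so small that $K\subset\{\rho<-c_0\}$. Put $K_i=\{\rho\le-t_0/i\}$ for $1\le i\le4$. By the
noncritical case, we have a map $f$ which is admissible near $K_4$. After a homotopy, $\phi=df$ near $K_4$.

Apply Lemma \ref{lem:handle} to $K_4$ and $E$. Extend $F_0$ smoothly to a neighbourhood of $K_4\cup E$ in $X$,
so that it equals $(f,z)$ near $K_4$ and $\dibar F_0$ vanishes to infinite order along $\R^n$. Then
$F_0^*\alpha$ vanishes near $K_4$ and to infinite order on $E$. The construction in Sect.\ \ref{sec:formulas}
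gives a complement of $df_0$ which is holomorphic near $K_4$ and smooth on $E$.

We now use Mergelyan's theorem on the handlebody $K_4\cup E$ (see \cite[Theorem 3.2 and its proof]{F04} and
\cite[Sect.\ 3.8]{F17}). It says that a section of a holomorphic submersion, holomorphic near $K_4$ and smooth
on $E$, is a uniform limit on $K_4\cup E$ of sections holomorphic near this set. For functions which are
$\dibar$-flat along $E$, the convergence on $E$ includes all partial derivatives up to any given order.

First we fix a holomorphic $\nu$ with Lagrangian images which is so close to the complement that
$\beta\mapsto\omega(\nu\beta,df_0)$ is invertible over $K_4\cup E$. Next we approximate $F_0$ by holomorphic maps
$F$, with convergence of $2$-jets on $K_3\cup E$. By \eqref{eq:correction} and the implicit function theorem,
$F_{\nu\beta}^*\alpha=0$ has a holomorphic solution $\beta$ near $K_3\cup E$, whose $1$-jet tends to zero on this
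set. We obtain an exact Lagrangian immersion $f_1$ near $K_3\cup E$ which is close to $f$ on $K_3$, is therefore
injective on $K_2$, and has differential homotopic to $\phi$.

The set $K_3\cup E$ has a basis of Stein neighbourhoods \cite[Theorem 3.1]{F04}. By Proposition
\ref{prop:convex}, we may also assume that $f_1$ has finitely many double pairs in a compact neighbourhood of
$K_3\cup E$. Each pair has a point outside $K_2$; let $P$ be the finite set of these points. Let $\gamma_t$, for
small $t\in\C^m$, be the composition of the flows of $m$ holomorphic vector fields spanning $TX$. For $p\in P$,
the map $t\mapsto\gamma_t^{-1}(p)$ is a submersion near $0$, and $E$ has measure zero in $X$. So
$\gamma_t(E)\cap P=\varnothing$ and $\gamma_t(K_1)\subset K_2$ for almost every small $t$.

For such $t$, the map $f_1\circ\gamma_t$ is admissible near $K_1\cup E$, and hence near $\{\tau\le c\}$ for a small
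$c>0$. The noncritical case, applied to $\tau$, gives a map which is admissible near
$\{\tau\le2c_0\}\supset\{\rho\le c_0\}$. We have passed the critical level.
\end{proof}

\section{Cotangent bundles as Runge domains in $\C^{2n}$}\label{sec:cotangent}

We can now prove the main result of the paper.

\begin{theorem}\label{th:main}
Let $X$ be a Stein manifold of dimension $n\ge2$ with a formal Lagrangian immersion $\phi$. Let $K\subset X$ be a
compact $\Oscr(X)$-convex set, possibly empty, and let $f$ be an exact Lagrangian embedding of a neighbourhood of
$K$ with $df$ homotopic to $\phi$ over $K$. Then there is an exact symplectic biholomorphism $E$ of $T^*X$ onto a
Runge open subset of $\C^{2n}$ such that $E|_X$ is as close as desired to $f$ on $K$, and $d(E|_X)$ is homotopic to
$\phi$ over every compact subset of $X$.
\end{theorem}

We shall use a simple stability property of Runge sets.

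\begin{lemma}\label{lem:stable}
Let $G_k,G:W\to Y$ be embeddings between Stein manifolds of the same dimension, with $G_k\to G$ locally uniformly.
Let $W_0\Subset W$ be Runge in $W$. If $G(W)$ is Runge in $Y$, then so is $G_k(W_0)$ for large $k$. If every
$G_k(W)$ is Runge in $Y$, then so is $G(W_0)$.
\end{lemma}

\begin{proof}
Choose a Runge set $W_1$ with $W_0\Subset W_1\Subset W$. For large $k$ we have
$G_k(W_0)\subset G(W_1)\subset G_k(W)$. The first of these sets is Runge in the third, hence in the second, and the
second is Runge in $Y$. For the other statement, interchange $G$ and $G_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\rho$ be a strongly plurisubharmonic exhaustion function on $X$. Choose holomorphic vector fields
$\xi_1,\dots,\xi_m$ spanning $TX$, and put $|\beta|^2=\sum|\beta(\xi_i)|^2$ for $\beta\in T^*X$. The {\em tubes}
\[
	T(c,r)=\{(p,\beta)\in T^*X:\rho(p)<c,\ |\beta|<r\}
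\]
are relatively compact and Runge in $T^*X$, and they exhaust it. Call a map from a tube {\em good} if it is an exact
symplectic embedding with Runge image, and its restriction to the zero section is admissible near every compact
subset. Theorem \ref{th:compact}, Proposition \ref{prop:convex} and Lemma \ref{lem:Weinstein} give a good map on a
thin tube containing $K$ which approximates $f$ on $K$.

We claim that a good map $E$ on a tube $T$ is a locally uniform limit of good maps defined on any given larger tube
$T'=T(c',r')$.

By Theorem \ref{th:compact} and Proposition \ref{prop:convex}, there is a map $f'$, admissible near
$\{\rho\le c'\}$ and mapping this set onto a polynomially convex one, which approximates $E$ on a large compact
subset of $T\cap X$. On a slightly smaller set we have $E^{-1}\circ f'=\beta_0\circ a$, where $a$ is an embedding
close to the identity and $\beta_0$ is a small exact $1$-form. Let $G$ be the cotangent lift of $a$, followed by
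translation by $\beta_0$. It is exact symplectic and close to the identity. By Lemma \ref{lem:stable}, $E\circ G$ is
good on a slightly smaller tube. Replacing $E$ by $E\circ G$ and shrinking $T$, we may assume that $E=f'$ on
$T\cap X$.

Let $\Theta$ be the extension of $f'$ near $\{\rho\le c'\}$ given by Lemma \ref{lem:Weinstein}. Write
$\delta_t(p,\beta)=(p,t\beta)$, and for $0<s\le1$ put
\[
	E^s=s^{-1}E\circ\delta_{s^2},\qquad \Theta^s=s^{-1}\Theta\circ\delta_{s^2}.
\]
These maps are exact symplectic, because $\delta_t$ multiplies $\lambda_X$ by $t$ and the dilation of $\C^{2n}$ by
$s^{-1}$ multiplies $\lambda$ by $s^{-2}$. Each $E^s$ is good on $T$, and $\Theta^s$ is good on $T'$ when $s$ is small.

Fix a tube $T_0\Subset T$. The map $\gamma=\Theta^{-1}\circ E$ is defined near $T\cap X$, is symplectic, and fixes
the zero section pointwise. In local cotangent coordinates it therefore has the form
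$(u,\beta)\mapsto(u+O(|\beta|),\beta+O(|\beta|^2))$. So the symplectic maps
$\gamma_t=\delta_t^{-1}\circ\gamma\circ\delta_t$ extend holomorphically to $t=0$, where they equal the identity.
They preserve $\lambda_X$ up to exact forms, since they fix the zero section, onto which a tube retracts. Note that
$E^s=\Theta^s\circ\gamma_{s^2}$.

For small $s$, the maps $E^t$ with $1\ge t\ge s$, followed by $\Theta^s\circ\gamma_t$ with $s^2\ge t\ge0$, form an
isotopy of exact symplectic embeddings of $T_0$ from $E$ to $\Theta^s$. All images are Runge; for the second part
this follows from Lemma \ref{lem:stable}, applied to $\gamma_t$. Theorem \ref{th:AL} gives symplectic automorphisms
$\Phi_k$ with $\Phi_k\circ\Theta^s\to E$ on $T_0$. The maps $\Phi_k\circ\Theta^s$ are good on $T'$, since
$d\Phi_k:\C^{2n}\to\mathrm{Sp}(2n,\C)$ is homotopic to the constant identity. This proves the claim.

Applying the claim along an exhaustion by tubes, we get good maps which converge locally uniformly to a holomorphic
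map $E:T^*X\to\C^{2n}$, close to $f$ on $K$. The limit is exact symplectic, hence locally biholomorphic, and so it is
injective by Hurwitz's theorem. By Lemma \ref{lem:stable}, its image is an increasing union of Runge sets, so it is
Runge. The statement on homotopy follows from $C^1$ convergence on compact sets.
\end{proof}

\begin{corollary}\label{cor:main}
For a Stein manifold $X$ of dimension $n\ge2$, the following are equivalent.
\begin{enumerate}[\rm (a)]
\item The complex symplectic vector bundle $TX\oplus T^*X$ is topologically trivial.
\item $X$ is biholomorphic to a locally closed complex Lagrangian submanifold of $\C^{2n}$.
\item $T^*X$ is exact symplectically biholomorphic to a Runge open subset of $\C^{2n}$.
\end{enumerate}
When they hold, the restriction of $\lambda$ to the submanifold in {\rm (b)} can be made to represent any given
class in $H^1(X,\C)$.
\end{corollary}

\begin{proof}
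A trivialisation as in (a) restricts to a formal Lagrangian immersion, so Theorem \ref{th:main} gives (c). The image
of the zero section gives (b). If (b) holds, the differential of the embedding and a complement of it give (a).
Finally, every class in $H^1(X,\C)$ contains a closed holomorphic $1$-form, whose graph can replace the zero section.
\end{proof}

\begin{corollary}\label{cor:low}
The conditions of Corollary \ref{cor:main} hold for every Stein manifold of dimension $2$ or $3$, and for every
parallelisable Stein manifold of dimension $n\ge2$. They hold for a Stein fourfold $X$ if and only if
$c_1(X)^2=2c_2(X)$ in $H^4(X,\Z)$.
\end{corollary}

\begin{proof}
The parallelisable case is clear. A Stein $n$-manifold has the homotopy type of a CW complex of dimension at most $n$.
The classifying space of $\mathrm{Sp}(2n,\C)$ is $3$-connected, and its fourth homotopy group is $\Z$, with $c_2$
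taking the value $\pm1$ on a generator. So there is no obstruction for $n\le3$, and for $n=4$ the only one is
$c_2(TX\oplus T^*X)=2c_2(X)-c_1(X)^2$.
\end{proof}

\begin{example}
The obstruction does occur. Let $X$ be the affine fourfold of pairs consisting of a point of $\CP^2$ and a line not
through it. Projection to the point is a homotopy equivalence with $\CP^2$, and $c(TX)=(1+h)^3(1-h)^3=1-3h^2$, where
$h$ is the hyperplane class. Thus $2c_2-c_1^2=-6h^2\ne0$.
\end{example}

\begin{remark}
The affine quadric $\{w_0^2+w_1^2+w_2^2=1\}$ is the complexification of the $2$-sphere. By Corollary \ref{cor:low} it
has a Lagrangian embedding in $\C^4$. No such embedding commutes with complex conjugation, since its real points would
form a Lagrangian sphere in $\R^4$, contrary to \cite{G85}.
\qed\end{remark}

Our construction does not keep the newly attached caps away from a given ball, which leaves the following question.

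\begin{problem}\label{prob:proper}
Under the conditions of Corollary \ref{cor:main}, is $X$ biholomorphic to a closed complex Lagrangian submanifold of
$\C^{2n}$?
\end{problem}

\end{document}
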